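\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,esint}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title[The optimal gap for $(p,q)$-elliptic systems]{The optimal gap in the $W^{1,q}$ estimate for $(p,q)$-elliptic systems in divergence form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove interior $W^{1,q}$ estimates, higher differentiability and existence of weak solutions for autonomous $(p,q)$-elliptic systems in the range $q\le np/(n-2)$, and we show that this range is optimal. The result holds for variational systems if $p>2-2/n$ and for arbitrary strongly monotone systems if $p\ge3$. No bound on the derivative of the field is needed. For variational systems we determine the exact range of the estimate for every $p>1$, endpoints included.
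\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge2$, be open and bounded. We study maps $u:\Omega\to\R^N$ that solve
\begin{equation}\label{dir}
\dv A(Du)=0\quad\text{in }\Omega,\qquad u=u_0\quad\text{on }\partial\Omega,
\end{equation}
where $A:\R^{nN}\to\R^{nN}$ is continuous and, without loss of generality, $A(0)=0$. Put
\[
\br\xi=(1+|\xi|^2)^{1/2},\qquad V_s(\xi)=\br\xi^{\frac{s-2}2}\xi,\qquad Q(\xi,\eta)=(A(\xi)-A(\eta))\cdot(\xi-\eta).
\]
Throughout, $1<p\le q<\infty$, $V=V_p$, and there are $m,M>0$ such that
\begin{equation}\label{N}
Q(\xi,\eta)\ge m|V(\xi)-V(\eta)|^2,\qquad |A(\xi)|\le M\br\xi^{q-1}\qquad\text{for all }\xi,\eta.
\end{equation}
A \emph{local solution} is a map $u\in W^{1,q}_\loc(\Omega;\R^N)$ with $\int A(Du)\cdot D\varphi=0$ for all compactly supported $\varphi\in W^{1,q}(\Omega;\R^N)$. It is a \emph{weak solution} of \eqref{dir} if also $u-u_0\in W^{1,p}_0(\Omega;\R^N)$.

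Two further conditions will be used in some statements. The first is that $A$ is locally Lipschitz and, almost everywhere,
\begin{equation}\label{C}
\begin{gathered}
DA(\xi)\zeta\cdot\zeta\ge m\br\xi^{p-2}|\zeta|^2,\qquad |DA(\xi)|\le M\br\xi^{q-2},\\
|DA(\xi)-DA(\xi)^T|\le M\br\xi^{\frac{p+q-4}2}.
\end{gathered}
\end{equation}
This implies \eqref{N}, with other constants. The second is
\begin{equation}\label{P}
A=DF+A_1,\quad F\in C^1\text{ convex},\quad A_1\text{ monotone},\quad |A_1(\xi)|\le M\br\xi^{p/q'},
\end{equation}
where $q'=q/(q-1)$. It covers all variational systems and their monotone perturbations with standard $p$-growth.

We ask for which exponents all local solutions satisfy
\begin{equation}\label{est}
\int_{\Omega'}\big(|Du|^q+|DV(Du)|^2\big)\,dx\le C\qquad\text{for }\Omega'\Subset\Omega,
\end{equation}
with $C$ depending only on $n,N,p,q,m,M,\Omega',\Omega$ and an upper bound for $\|Du\|_{L^p(\Omega)}$. Recall that $|DV(Du)|^2$ is comparable to $\br{Du}^{p-2}|D^2u|^2$. Bul\'{\i}\v{c}ek, Cupini, Stroffolini and Verde \cite{BCSV} proved \eqref{est} for solutions in $W^{1,\max\{q,2\}}_\loc$, assuming \eqref{C} and $q<p(n+2)/n$. Our main result is the following.

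\begin{theorem}\label{T1}
Let $A$ satisfy \eqref{N} and let
\begin{equation}\label{gap}
(n-2)q\le np.
\end{equation}
Then every local solution satisfies \eqref{est} in each of the following cases:
\begin{itemize}
\item[i)] $p\ge3$;
\item[ii)] \eqref{P} holds and $\frac1p-\frac1q<\frac1{n-1}$;
\item[iii)] \eqref{C} holds and $q<p\frac{n+1}{n-1}$.
\end{itemize}
\end{theorem}

The inequality in ii) follows from \eqref{gap} when $p>2-2/n$. For $n=2$, cases i) and ii) put no restriction on $q$.

For bounded solutions, \eqref{est} was obtained in \cite{BCSV} under \eqref{C}, $q<p+2$ and $p<n$. Our method also removes hypotheses from this result.

\begin{theorem}\label{T2}
Let $A$ satisfy \eqref{N} with $q<p+2$. Assume that $p\ge3$, or that $p\ge2$ and \eqref{P} holds. Then every bounded local solution satisfies \eqref{est}, with $C$ depending also on $\|u\|_{L^\infty(\Omega)}$.
\end{theorem}

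Set $j=0$ if \eqref{P} is assumed and $j=1$ otherwise, and define
\begin{equation}\label{nu}
\nu=q-1-j,\qquad \ell=\frac{p(q-j)}{p-j}\ge q.
\end{equation}

\begin{theorem}\label{T3}
Under the hypotheses of Theorem~\ref{T1}, problem \eqref{dir} has a weak solution for every $u_0\in W^{1,\ell}(\Omega;\R^N)$.
\end{theorem}

\begin{corollary}\label{Cor}
Let $A=DF$ satisfy \eqref{N}, and assume \eqref{gap} and $\frac1p-\frac1q<\frac1{n-1}$. Let $u\in W^{1,p}_\loc$ be a local minimizer of $\int F(Du)$ with $F(Du)\in L^1_\loc$. Then $u\in W^{1,q}_\loc$ and $V(Du)\in W^{1,2}_\loc$. If moreover $N=1$, $p\ge2$, $(n-2)q<np$, $F\in C^2$ and \eqref{C} holds, then $u$ is locally Lipschitz.
\end{corollary}

The last theorem concerns optimality. We say that \eqref{est} \emph{fails} in a class of fields if there are fields $A_k$ in the class, with common constants $m,M$, and corresponding solutions $u_k\in W^{1,q}(B_1;\R^N)$, such that $\|Du_k\|_{L^p(B_1)}$ is bounded and $\|Du_k\|_{L^q(B_{1/2})}\to\infty$.

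\begin{theorem}\label{T4}
Let $n\ge3$. Estimate \eqref{est} fails in the following subclasses of \eqref{N}:
\begin{itemize}
\item[a)] $A=DF$ with \eqref{C} and a suitable $N$, if $q>np/(n-2)$;
\item[b)] $A=DF$ and $N=1$, if $(n-1)(q-p)\ge pq$;
\item[c)] $A=DF$ with \eqref{C} and $N=1$, if $(n-1)(q-p)\ge p\max\{2,q\}$;
\item[d)] $N=2$, if $q>2$ and $(n-1)(q-p)\ge p(q-1)$;
\item[e)] \eqref{C} and $N=2$, if $p\le2-2/n$ and $(n-1)(q-p)\ge2p$.
\end{itemize}
In case {\rm a)} there are also such a field and a smooth $u_0$ for which \eqref{dir} has no weak solution in $B_1$.
\end{theorem}

Theorems~\ref{T1} and~\ref{T4} together give the following characterizations.
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{l|l}
class of fields & \eqref{est} holds for all $N$ if and only if\\ \hline
$A=DF$ with \eqref{N} & \eqref{gap} and $(n-1)(q-p)<pq$\\
$A=DF$ with \eqref{C} & \eqref{gap} and $(n-1)(q-p)<p\max\{2,q\}$\\
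\eqref{N} or \eqref{C}, with $p\ge3$ & \eqref{gap}\\
\eqref{C}, with $p\le2-2/n$ & $(n-1)(q-p)<2p$
\end{tabular}
\end{center}
By b) and d), the number $3$ in Theorem~\ref{T1}~i) cannot be replaced by a smaller number independent of $n$. We do not determine the exact range for general non-variational fields when $p<3$, except in the last row of the table. Remark~\ref{rem} gives a further sufficient condition there.

The regularity theory under $(p,q)$-growth goes back to Marcellini, see \cite{Mar}, where the condition on the skew-symmetric part in \eqref{C} appears. For vectorial minimizers with $p\ge2$ and an upper bound on $D^2F$, Esposito, Leonetti and Mingione \cite{ELM} proved $W^{1,q}$ regularity for $q/p<1+2/n$. Sch\"affner \cite{Sch} reached $q/p<1+2/(n-1)$ and left the optimality of this bound open; see \cite{BGS} for a recent account. Without an upper bound on $D^2F$, Carozza, Kristensen and Passarelli di Napoli \cite{CKP2} obtained $q/p<1+1/(n-1)$. To our knowledge these were the best general results. Condition \eqref{gap} reads $q/p\le1+2/(n-2)$.

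Higher differentiability is known for $q/p<1+2/(n-3)$ under the additional Legendre growth condition of De Filippis, Koch and Kristensen \cite{DKK}, which bounds $D^2F$ by a power of $DF$. For bounded minimizers and the gap $q<p+2$ see \cite{CKP1}. The Lipschitz statement in Corollary~\ref{Cor} improves, for $p\ge2$, the conditions $q/p<1+2/(n-1)$ of Bella and Sch\"affner \cite{BS1,BS2} and $q<3p$ of \cite{Sch2} in the plane. The threshold in ii) is the one for local boundedness of scalar minimizers \cite{Gia,Mar,HS}.

We use several known ideas. Cut-off functions adapted to well chosen spheres come from \cite{BS1,HS,Sch}, and case iii) is essentially the argument of \cite{Sch} applied to the Caccioppoli inequality of \cite{BCSV}. Integrability of the stress $A(Du)$ was combined with an iteration of fractional difference quotients in \cite{CKP2}. The new step is that the bound for the stress is improved along with the bound for $Du$. We obtain it from the full quantity $Q$, by comparing $Du$ with its mean on a suitably chosen scale. Example a) follows the strategy of \v{S}ver\'ak and Yan \cite{SY}, who fit a convex integrand to an equivariant homogeneous map. The other examples concentrate along a line, as do those of \cite{Gia,Mar}.

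Section~\ref{S2} contains algebraic inequalities and Section~\ref{S3} Caccioppoli inequalities. Theorems~\ref{T1} and~\ref{T2} are proved in Section~\ref{S4}, Theorem~\ref{T3} and Corollary~\ref{Cor} in Section~\ref{S5}, and Theorem~\ref{T4} in Section~\ref{S6}.

\section{Auxiliary algebraic inequalities}\label{S2}

We use freely the standard equivalence
\begin{equation}\label{V}
|V_s(\xi)-V_s(\eta)|\approx(\br\xi+\br\eta)^{\frac{s-2}2}|\xi-\eta|\qquad(s>1).
\end{equation}
With $w=|V(\xi)-V(\eta)|$ we have $\br\xi+\br\eta\approx\br\eta+w^{2/p}$. Hence $|\xi-\eta|\approx f(w)$, where $f(w)=(\br\eta+w^{2/p})^{1-p/2}w$. Since $f$ increases and $f(w)/w^2$ decreases,
\begin{equation}\label{V2}
|\xi-\eta|\le C(\br\eta+W^{2/p})^{1-p/2}\,W\Big(1+\frac{|V(\xi)-V(\eta)|^2}{W^2}\Big)\qquad\text{for all }W>0.
\end{equation}

\begin{lemma}\label{L1}
Assume \eqref{N}. For all $\xi,\eta$ and all $t\ge\br\eta$,
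\begin{align}
|A(\xi)|&\le C\big(t^{-1}Q(\xi,\eta)+t^\nu(t+|\xi|)^j\big),\label{K}\\
|A(\xi)|^{\ell'}+\br\xi^p&\le C(1+A(\xi)\cdot\xi).\label{K0}
\end{align}
If \eqref{C} holds, then also
\begin{equation}\label{K2}
|A(\xi)-A(\eta)|^2\le C(\br\xi+\br\eta)^{q-2}Q(\xi,\eta).
\end{equation}
\end{lemma}

\begin{proof}
Let $|e|=1$ and $\zeta=\eta+te$. The inequality $Q(\xi,\zeta)\ge0$ gives
\[
tA(\xi)\cdot e\le Q(\xi,\eta)+A(\eta)\cdot(\xi-\eta)-A(\zeta)\cdot(\xi-\zeta)\le Q(\xi,\eta)+Ct^{q-1}(t+|\xi|).
\]
This is \eqref{K} for $j=1$. Under \eqref{P} we have $|DF|\le2M\br\cdot^{q-1}$, and convexity gives
\[
DF(\eta)\cdot(\xi-\eta)+DF(\xi)\cdot(\zeta-\xi)+DF(\zeta)\cdot(\eta-\zeta)\le0.
\]
As $A_1$ is monotone, it follows that $tDF(\xi)\cdot e\le Q(\xi,\eta)+Ct^q$. Moreover
$t|A_1(\xi)|\le M(\br\xi^p+t^q)\le C(Q(\xi,\eta)+t^q)$. This proves \eqref{K} for $j=0$.

Let $E=1+A(\xi)\cdot\xi=1+Q(\xi,0)$. Then $\br\xi^p\le CE$ by \eqref{N}. By \eqref{K} with $\eta=0$ and Young's inequality, $t|A(\xi)|\le C(E+t^\ell)$ for $t\ge1$. The choice $t=E^{1/\ell}$ gives \eqref{K0}.

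Under \eqref{C} we have $|DA(\xi)\zeta|^2\le C\br\xi^{q-2}DA(\xi)\zeta\cdot\zeta$. For the symmetric part of $DA$ this follows from the second bound in \eqref{C}, and for the skew part from the other two. Integration along segments and the Cauchy--Schwarz inequality give \eqref{K2}.
\end{proof}

We next fix the exponents for the iteration. Let $q>p$ and $0<a\le2$. Define
\[
\beta=\max\Big\{\frac{n-1-a}p,\frac1{q-p}\Big\}\ \text{ for Theorem~\ref{T1}},\qquad
\beta=\max\Big\{1,\frac1{q-p}\Big\}\ \text{ for Theorem~\ref{T2}},
\]
and
\begin{equation}\label{exp}
\begin{gathered}
b=a/\beta,\qquad d=a+p\beta,\qquad\lambda=(q-p)\beta\ge1,\\
\gamma_0(a)=\max\Big\{\frac{a\lambda}{a+\lambda},\frac{\lambda(1+b)}{\nu+1+b}\Big\}.
\end{gathered}
\end{equation}

\begin{lemma}\label{L2}
In cases {\rm i)} and {\rm ii)} of Theorem~\ref{T1}, and in Theorem~\ref{T2}, the function $\gamma_0$ is continuous and $\gamma_0<1$ on $(0,2]$. In cases {\rm i)} and {\rm ii)} we also have $\frac1p-\frac1\ell<\frac1{n-1}$.
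\end{lemma}

\begin{proof}
In all these cases $\nu>0$, and continuity is clear. We have to show that
\begin{equation}\label{cond}
(a-1)\lambda<a\qquad\text{and}\qquad\Theta:=(\lambda-1)(1+b)<\nu.
\end{equation}
This is obvious if $\lambda=1$, so let $\lambda>1$. Note that $1+q-p\le\nu$ when $p\ge2+j$.

For Theorem~\ref{T2} we have $\lambda=q-p<2$ and $b=a$. So the first inequality holds, and $\Theta\le3(\lambda-1)<1+q-p\le\nu$.

For Theorem~\ref{T1}, condition \eqref{gap} gives $\lambda\le2+(1-a)(q-p)/p$. Thus $\lambda<2$ if $a>1$, and the first inequality follows. Write
\[
\Theta=\lambda-1+a(q-p)(1-1/\lambda).
\]
For $a\le1$ we have $\lambda-1\le1+(1-a)(q-p)$, and for $a>1$ we have $\lambda<2$. In both cases $\Theta<1+q-p$. This settles case i).

Put $\Gamma=(n-1)(q-p)$, so that \eqref{gap} reads $\Gamma\le p+q$. Since $a(q-p)=\Gamma-p\lambda$, the inequality $\Theta<\nu$ is equivalent to
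\begin{equation}\label{f}
\Gamma<f(\lambda-1),\qquad f(y):=p-1+\nu+(p-1)y+\nu/y.
\end{equation}
In case ii), $\nu=q-1$ and $\Gamma<pq$. If $(p-1)(q-1)>1$, then
\[
f\ge p+q-2+2\sqrt{(p-1)(q-1)}>p+q\ge\Gamma.
\]
Otherwise $f$ decreases on $(0,q-1]$. Since $\lambda\le\Gamma/p<q$, we get $f(\lambda-1)\ge f(q-1)=pq>\Gamma$.

The last assertion means $\Gamma<p(q-j)$. It is assumed in ii). In i) it follows from $p+q<p(q-1)$, which holds for $q>p\ge3$.
\end{proof}

\begin{remark}\label{rem}
We have $p(q-j)=f(\nu)\ge\min f=(\sqrt{p-1}+\sqrt\nu)^2$. Apart from \eqref{gap} and Lemma~\ref{L2}, the proof of case i) uses only $p\ge2$. Hence i) may be replaced by
\[
p\ge2\quad\text{and}\quad(n-1)(q-p)<\big(\sqrt{p-1}+\sqrt{q-2}\big)^2.
\]
For $n=2$ this allows all $2\le p\le q$.
\end{remark}

\section{Caccioppoli inequalities}\label{S3}

Let $u$ be a local solution. For $h\in\R^n$ write $\delta_hf=f(\cdot+h)-f$ and
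\[
\sigma=A(Du),\qquad v=V(Du),\qquad Q_h=\delta_h\sigma\cdot\delta_hDu\ge0,\qquad\bar\sigma=\int_0^1\sigma(\cdot+\tau h)\,d\tau.
\]
Let $\phi$ be Lipschitz with compact support and $\operatorname{supp}\phi+[0,1]h\subset\Omega$. Testing with $\phi\,\delta_hu$ gives
\begin{equation}\label{I1}
\int\phi\,Q_h=-\int\delta_h\sigma\cdot(\delta_hu\otimes D\phi).
\end{equation}
We have $\delta_h\sigma=\partial_h\bar\sigma$, where $\partial_h=h\cdot D$, and $\dv\bar\sigma=0$. For smooth $w$ and $\phi$, integrate by parts and test $\dv\bar\sigma=0$ with $w\,\partial_h\phi$. The second derivatives of $\phi$ cancel, and
\[
\int\delta_h\sigma\cdot(w\otimes D\phi)=\int\bar\sigma\cdot(\partial_h\phi\,Dw-\partial_hw\otimes D\phi).
\]
By approximation, for Lipschitz $\phi$ and $w\in W^{1,q}$,
\begin{equation}\label{I2}
\Big|\int\delta_h\sigma\cdot(w\otimes D\phi)\Big|\le2|h|\int|\bar\sigma||Dw||D\phi|.
\end{equation}

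We shall use the iteration lemma \cite[Lemma 6.1]{Giu}: if $J\ge0$ is bounded and $J(t)\le\frac12J(t')+K(t'-t)^{-c}$ for $\rho\le t<t'\le\rho'$, then $J(\rho)\le C(c)K(\rho'-\rho)^{-c}$.

Call $A$ \emph{regular} if $Q(\xi,\eta)\ge\eps|V_q(\xi)-V_q(\eta)|^2$ for some $\eps>0$.

\begin{lemma}\label{L3}
Let either $s=p\ge2$ and $g=|\sigma|\br{Du}^{1-p/2}$, or let $A$ be regular, $s=q$ and $g=\br{Du}^{q/2}$. For concentric balls $B_\rho\Subset B_{\rho'}\Subset\Omega$,
\[
\int_{B_\rho}|DV_s(Du)|^2\le\frac C{(\rho'-\rho)^2}\int_{B_{\rho'}}g^2.
\]
In the second case $C$ depends on $\eps$.
\end{lemma}

\begin{proof}
Let $w=V_s(Du)$, $z=x+\tau h$ and $\Delta=|w(x+h)-w(z)|+|w(z)-w(x)|$. In both cases \eqref{V} gives
\begin{equation}\label{three}
|\sigma(z)||\delta_hDu(x)|\le C\big(g(x)+g(z)+g(x+h)\big)\Delta.
\end{equation}
Fix $r>0$ and put $J(t)=\sup_{|h|\le r}\int_{B_t\cap(B_t-h)}|\delta_hw|^2$. Let $\psi$ be a standard cut-off between $B_t$ and $B_{t'}$, and take $\phi=\min\{\psi,\psi(\cdot+h)\}$. On its support $x$, $z$ and $x+h$ lie in $\overline{B_{t'}}$. So \eqref{I1}--\eqref{three} give
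\[
J(t)\le Cr(t'-t)^{-1}\|g\|_{L^2(B_{\rho'})}J(t')^{1/2}.
\]
Apply Young's inequality and the iteration lemma, divide by $r^2$ and let $r\to0$.
\end{proof}

\begin{lemma}\label{L4}
Let $A$ be regular and let $\psi\ge0$ be Lipschitz with compact support in $\Omega$. Then, with $C$ independent of $\eps$,
\begin{equation}\label{Cac1}
\int\psi^2|Dv|^2\le C\int|D\psi|^2|\sigma|^2\br{Du}^{2-p}.
\end{equation}
If \eqref{C} holds, then also
\begin{equation}\label{Cac2}
\int\psi^2|Dv|^2\le C\int|D\psi|^2\br{Du}^q.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{L3}, $V_q(Du)\in W^{1,2}_\loc$. Hence $v\in W^{1,2}_\loc$ and $u\in W^{2,1}_\loc$. Keep the notation of that lemma with $s=q$, and let $\phi=\psi^2$, $h=re_k$, $r\to0$. The functions $\Delta/r$ are bounded in $L^2$. By \eqref{three}, the functions $|\bar\sigma||\delta_hDu|/r$ are therefore equi-integrable. They converge in measure to $|\sigma||\partial_kDu|$. Thus \eqref{I1} and \eqref{I2} give
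\[
m\int\psi^2|\partial_kv|^2\le4\int\psi|D\psi||\sigma||\partial_kDu|.
\]
Since $|\partial_kDu|\le C\br{Du}^{1-p/2}|\partial_kv|$, this proves \eqref{Cac1}.

For \eqref{Cac2}, insert $|\delta_hu(x)|\le r\int_0^1|Du(z)|\,d\tau$ in \eqref{I1}, and put $\Lambda=\br{Du(x)}+\br{Du(x+h)}$. Where $|Du(z)|\le2\Lambda$, inequality \eqref{K2} gives
\[
2r\psi|D\psi||\delta_h\sigma||Du(z)|\le\tfrac12\psi^2Q_h+Cr^2|D\psi|^2\Lambda^q.
\]
The set of the remaining pairs $(x,\tau)$ has measure tending to zero. On it $|\delta_h\sigma||Du(z)|\le Cg(z)\Delta$, so it contributes $o(r^2)$. Divide by $r^2$ and pass to the limit.
\end{proof}

\section{Proof of Theorems~\ref{T1} and~\ref{T2}}\label{S4}

\subsection{Reductions and case iii)}
By scaling and covering we may assume that $\Omega=B_1$, $u\in W^{1,q}(B_1)$ and $\int_{B_1}u=0$. Constants may now depend on the quantities allowed in the theorems, and on radii and exponents once these are fixed.

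For Theorem~\ref{T1} it is enough to bound $Dv$ in $L^2_\loc$, because \eqref{gap} and the Sobolev inequality then bound $Du$ in $L^q_\loc$. For that theorem we may also assume that $A$ is regular. Indeed, let
\begin{equation}\label{Aeps}
\Phi_s(\xi)=\br\xi^s/s,\qquad A_\eps=A+\eps D\Phi_q,\qquad0<\eps\le1.
\end{equation}
These fields are regular and satisfy the hypotheses uniformly in $\eps$. The theory of monotone operators gives solutions $u_\eps\in u+W^{1,q}_0(B_1)$ for $A_\eps$, and
\[
\int Q(Du_\eps,Du)=\eps\int D\Phi_q(Du_\eps)\cdot(Du-Du_\eps)\le\eps\int\Phi_q(Du).
\]
So $V(Du_\eps)\to v$ in $L^2$, and uniform estimates for $u_\eps$ pass to $u$. If $q=p$, both theorems now follow from \eqref{Cac1}. From here on $q>p$.

For $\frac12\le\rho<\rho'<1$ and a measurable set $I\subset(\rho,\rho')$ with $|I|\ge(\rho'-\rho)/2$, put
\[
S_I=\{x:|x|\in I\},\qquad\phi_I(x)=|I\cap(|x|,1)|/|I|.
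\]
Then $\phi_I=1$ on $B_\rho$, $\phi_I=0$ outside $B_{\rho'}$, and $|D\phi_I|\le2(\rho'-\rho)^{-1}\mathbf 1_{S_I}$.

In case iii), let $w=\br{Du}^{p/2}$, $J(t)=\int_{B_t}(w^2+|Dv|^2)$ and $\theta=(n-1)(q-p)/(2p)<1$. The Gagliardo--Nirenberg inequality on spheres and $|Dw|\le C|Dv|$ give
\[
\int_{\partial B_t}\br{Du}^q\le C\Big(\int_{\partial B_t}(w^2+|Dv|^2)\Big)^\theta\Big(\int_{\partial B_t}w^2\Big)^{q/p-\theta}.
\]
Let $I$ be the set of $t\in(\rho,\rho')$ at which each integral on the right is at most four times its average over $(\rho,\rho')$. Then \eqref{Cac2} with $\psi=\phi_I$ gives $J(\rho)\le C+C(\rho'-\rho)^{-c}J(\rho')^\theta$, with $C,c$ independent of $\rho,\rho'$. Young's inequality and the iteration lemma finish this case.

In the rest of the section we treat i), ii) and Theorem~\ref{T2} together. Consider the statement
\begin{itemize}
\item[$(D_a)$] for each $\rho<1$ there are constants $C,r_0>0$ such that $\int_{B_\rho}Q_h\le C|h|^a$ for $|h|\le r_0$.
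\end{itemize}
We prove it first for some $a>0$, then for all $a<2$, and finally deduce \eqref{est}.

\subsection{A first fractional estimate}\label{first}
In cases i) and ii), Lemma~\ref{L2} gives $\ell_1>\ell$ such that $W^{1,p}$ embeds in $L^{\ell_1}$ on spheres. Choose $I$ so that $\|u\|^p_{W^{1,p}(\partial B_t)}\le C/(\rho'-\rho)$ for $t\in I$. Then $\|u\|_{L^{\ell_1}(S_I)}\le C(\rho'-\rho)^{-c}$. For bounded $u$ this holds for any $I$ and any $\ell_1>\ell$. Test the system with $\phi_Iu$ and use \eqref{K0}. For $E=1+\sigma\cdot Du$ we obtain
\[
\int_{B_\rho}E\le C+C(\rho'-\rho)^{-c}\Big(\int_{B_{\rho'}}E\Big)^{1/\ell'}.
\]
By the iteration lemma and \eqref{K0}, $\|\sigma\|_{L^{\ell'}(B_\rho)}\le C$ for every $\rho<1$.

Now fix $\rho<\rho'$ and a small $h$. Choose $I$ in the same way for $u$ and $u(\cdot+h)$ simultaneously. Then $\|\delta_hu\|_{L^{\ell_1}(S_I)}\le C$, while $\|\delta_hu\|_{L^p(S_I)}\le C|h|$. Interpolation gives $\|\delta_hu\|_{L^\ell(S_I)}\le C|h|^{a_0}$ with $a_0>0$. Hence \eqref{I1} with $\phi=\phi_I$ yields $(D_{a_0})$.

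\subsection{Pointwise bounds for the stress}
Fix $0<a<2$ and assume $(D_{a'})$ for some $a'>a$. Let $\beta,b,d,\lambda$ be as in \eqref{exp}. Fix radii $\frac12\le\rho<\rho_1<\rho_2<\rho_3<1$, a sufficiently small dyadic number $R_0$, and a Borel representative of $Du$. For dyadic $R\le R_0$, let $\xi_R(x)$ be the mean of $Du$ over the dyadic cube of side $R$ containing $x$. On $B_{\rho_3}$ define
\[
H(x)=\br{Du(x)}^p+\sum_{R\le R_0\text{ dyadic}}R^{-a}\Big(Q(Du(x),\xi_R(x))+\fint_{B_R(x)}|v(y)-v(x)|^2dy\Big).
\]
The function $H^{1/2}$ will serve as a fractional gradient of $v$ in the sense of Haj\l asz \cite{Haj}, and the terms with $Q$ will control $\sigma$.

If $\xi$ is the mean of $Du$ over a cube $K$, then
\[
\fint_KQ(Du,\xi)=\fint_K\sigma\cdot(Du-\xi)=\frac12\fint_K\fint_KQ(Du(x),Du(y))\,dx\,dy.
\]
By this identity, \eqref{N} and $(D_{a'})$, the term of index $R$ in $H$ has integral at most $CR^{a'-a}$. Therefore
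\begin{equation}\label{H}
\int_{B_{\rho_3}}H\le C.
\end{equation}

Write $u_s(x)=\fint_{B_s(x)}u$. For every constant matrix $\xi$,
\begin{equation}\label{us}
Du_s(x)=\fint_{B_s(x)}Du,\qquad\partial_su_s(x)=\fint_{B_1}(Du(x+sy)-\xi)\,y\,dy.
\end{equation}

\begin{lemma}\label{L5}
There is a set $G\subset B_{\rho_2}$ with the following properties.
\begin{itemize}
\item[(a)] $B_{\rho_2}\setminus G$ is covered by balls whose diameters have sum at most $(\rho_1-\rho)/4$.
\item[(b)] $|Du_s(x)|+|\partial_su_s(x)|\le Cs^{-\beta}$ for $x\in G$ and $s\le R_0/4$.
\item[(c)] If $z\in B_{\rho_2}$, $t\ge1$ and $\dist(z,G)\le t^{-1/\beta}$, then there is a matrix $\eta$ with $|\eta|\le Ct$ and $Q(Du(z),\eta)\le t^{-b}H(z)$. In particular,
\begin{equation}\label{grad}
\br{Du(z)}^p\le C\big(t^p+t^{-b}H(z)\big).
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
In cases i) and ii), let $G$ be the set of $x\in B_{\rho_2}$ such that $\int_{B_R(x)}H\le LR$ for all $R\le R_0/4$. By Vitali's covering lemma and \eqref{H}, (a) holds for a large constant $L$. For $x\in G$ and $R\le R_0/4$ put $\mu_R=(\fint_{B_R(x)}|v|^2)^{1/2}$. Then
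\begin{align*}
|\mu_R-\mu_{R/2}|^2&\le\fint_{B_{R/2}(x)}\fint_{B_R(x)}|v(y)-v(y')|^2\,dy\,dy'\\
&\le CR^a\fint_{B_R(x)}H\le CR^{a+1-n}\le CR^{-p\beta}.
\end{align*}
Summing over dyadic radii gives $\mu_R^2\le CR^{-p\beta}$, and so
\begin{equation}\label{morrey}
\fint_{B_R(x)}|Du|\le CR^{-\beta}.
\end{equation}
This proves (b). For (c), let $R$ be the largest dyadic number not exceeding $\min\{t^{-1/\beta},R_0\}$, and take $\eta=\xi_R(z)$. Then $Q(Du(z),\eta)\le R^aH(z)\le t^{-b}H(z)$. If $R$ is comparable to $R_0$, then $|\eta|\le C$. Otherwise the cube lies in a ball of comparable radius centred in $G$, and \eqref{morrey} gives $|\eta|\le Ct$. Inequality \eqref{grad} follows from \eqref{N}.

For Theorem~\ref{T2} take $G=B_{\rho_2}$. Integration by parts gives $|\xi_R|\le C/R$ and $|Du_s|+|\partial_su_s|\le C/s$. Since $\beta\ge1$, (b) and (c) follow with the same choice of $\eta$.
\end{proof}

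The next lemma is the central estimate.

\begin{lemma}\label{L6}
Let $\gamma_0(a)\le\gamma<1$, $0<\varrho\le1$, $z\in B_{\rho_2}$ and $\dist(z,G)\le\varrho$. Then
\begin{equation}\label{sb}
|\sigma(z)|\le C\varrho^{\beta+a-\gamma}\big(\varrho^{-d}+H(z)\big).
\end{equation}
If moreover $1\le\Lambda\le\varrho^{-\beta}$, $|Du(z)|\le C\Lambda$ and $H(z)\le\Lambda^p\varrho^{-a}$, then
\begin{equation}\label{sa}
|\sigma(z)|\le C\Lambda^{p-1}\varrho^{-\gamma}.
\end{equation}
\end{lemma}

\begin{proof}
We claim that for every $\Lambda$ with $\varrho^{-\gamma/(q-p)}\le\Lambda\le\varrho^{-\beta}$,
\begin{equation}\label{claim}
|\sigma(z)|\le C\Lambda^{p-1}\varrho^{-\gamma}\Big(1+\frac{|Du(z)|}\Lambda+\frac{\varrho^aH(z)}{\Lambda^p}\Big).
\end{equation}
Define $t$ by $t^\nu=\varrho^{-\gamma}\Lambda^{p-1-j}$. Then $t\ge1$ because $p\ge1+j$, and $t\le\Lambda$ by the lower bound on $\Lambda$. In particular $\varrho\le t^{-1/\beta}$. Lemma~\ref{L5}(c) and \eqref{K}, with $Ct$ in place of $t$, give
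\[
|\sigma(z)|\le Ct^{-1-b}H(z)+Ct^\nu(\Lambda+|Du(z)|)^j.
\]
So \eqref{claim} follows once we know that
\begin{equation}\label{ends}
\Lambda t^{-1-b}\le\varrho^{a-\gamma}.
\end{equation}
For fixed $\varrho$ the left side is a multiple of a power of $\Lambda$, so it suffices to check the two endpoints. If $\Lambda=\varrho^{-\gamma/(q-p)}$, then $t=\Lambda$ and the left side is $\varrho^{a\gamma/\lambda}$. Here \eqref{ends} follows from $\gamma\ge a\lambda/(a+\lambda)$. If $\Lambda=\varrho^{-\beta}$, then $t=\Lambda\varrho^{(\lambda-\gamma)/\nu}$ and the left side is $\varrho^{a-(\lambda-\gamma)(1+b)/\nu}$. Here \eqref{ends} follows from $\gamma\ge\lambda(1+b)/(\nu+1+b)$. The claim is proved.

The choice $\Lambda=\varrho^{-\beta}$ is allowed because $\lambda\ge1>\gamma$. For it, \eqref{grad} gives $|Du(z)|/\Lambda\le C(1+\varrho^dH(z))$, and \eqref{claim} yields \eqref{sb}. Finally, \eqref{sa} follows from \eqref{claim} if $\Lambda^{q-p}\ge\varrho^{-\gamma}$, and from $|\sigma(z)|\le C\Lambda^{q-1}$ otherwise.
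\end{proof}

\subsection{Improving the fractional estimate}
Keep the assumptions of the previous subsection and let $\gamma=\gamma(a)=\max\{\gamma_0(a),a/2\}<1$. We show that $(D_{a+1-\gamma})$ holds.

Let $r=|h|$ be small. By Lemma~\ref{L5}(a) there is $I\subset(\rho,\rho_1)$ with $|I|\ge(\rho_1-\rho)/2$ such that $x\in G$ and $x+h\in G$ for all $x\in S_I$. In \eqref{I1} take $\phi=\phi_I$ and split $\delta_hu=\delta_hu_r+\delta_h(u-u_r)$. Apply \eqref{I2} to the first part. For the second, use $u_r-u=\int_0^r\partial_su_s\,ds$. This gives
\begin{equation}\label{split}
\int_{B_\rho}Q_h\le C\int_{S_I}\Big(\int_0^1T_1(x,x+\tau h)\,d\tau+T_2(x,x)+T_2(x,x+h)\Big)dx,
\end{equation}
where
\begin{gather*}
T_1(x,z)=r|\sigma(z)||\delta_hDu_r(x)|,\qquad T_2(x,z)=|\sigma(z)|\int_0^r\omega(s)\,ds,\\
\omega(s)=|\partial_su_s(x)|+|\partial_su_s(x+h)|.
\end{gather*}
Put $\bar H=H(x)+H(x+h)+H(z)$, which we may assume finite. By \eqref{H}, it is enough to prove
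\begin{equation}\label{goal}
T_i(x,z)\le Cr^{1+a-\gamma}\bar H
\end{equation}
for the terms occurring in \eqref{split}. Note that $\dist(z,G)\le r$. Below, $y$ denotes either $x$ or $x+h$.

\smallskip
\emph{The case $\bar H\le r^{-d}$.} Let $t=\bar H^{1/(p+b)}$. Since $d=\beta(p+b)$, we have $t\le r^{-\beta}$ and $r^a\bar H\le t^p$. By \eqref{grad}, $\br{Du(z)}\le Ct$. Define $\Lambda$ and $\varrho$ by
\[
\Lambda=\min\big\{t,\ \br{Du(z)}+(r^a\bar H)^{1/p}\big\},\qquad\varrho^a=\Lambda^p/\bar H.
\]
Then $\Lambda\approx\br{Du(z)}+(r^a\bar H)^{1/p}$, $r\le\varrho\le1$ and $1\le\Lambda\le\varrho^{-\beta}$. Hence \eqref{sa} applies.

Averaging over $B_r(y)\subset B_{2r}(z)$, we get $|v(y)-v(z)|^2\le Cr^a\bar H$ from the definition of $H$. Consequently $\fint_{B_s(y)}|v-v(z)|^2\le Cr^a\bar H$ for all $s\le r$. Inequality \eqref{V2} with $W^2=r^a\bar H$ now gives
\[
\fint_{B_s(y)}|Du-Du(z)|\le C\Lambda^{1-p/2}(r^a\bar H)^{1/2}=C\Lambda(r/\varrho)^{a/2}.
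\]
By \eqref{us}, the same bound holds for $|\delta_hDu_r(x)|$ and $\omega(s)$. Therefore
\[
T_i\le Cr\Lambda^p\varrho^{-\gamma}(r/\varrho)^{a/2}=Cr^{1+a/2}\varrho^{a/2-\gamma}\bar H.
\]
Since $\varrho\ge r$ and $\gamma\ge a/2$, \eqref{goal} follows.

\smallskip
\emph{The case $\bar H>r^{-d}$.} By \eqref{sb} with $\varrho=r$ and Lemma~\ref{L5}(b),
\[
T_1\le Cr\cdot r^{\beta+a-\gamma}\bar H\cdot r^{-\beta},
\]
which is \eqref{goal}. In $T_2$ we have $z\in G$. Put $s_0=\bar H^{-1/d}<r$ and $s_*=\max\{s,s_0\}$. Then $\omega(s)\le Cs_*^{-\beta}$. For $s\ge s_0$ this is Lemma~\ref{L5}(b). For $s<s_0$ it follows from
\[
\fint_{B_s(y)}|Du|^p\le C\big(\br{Du(y)}^p+s^aH(y)\big)\le Cs_0^{-p\beta},
\]
where we used \eqref{grad} at $y$ with $t=s_0^{-\beta}$. For each $s$, apply \eqref{sb} with $\varrho=s_*$. Since $s\le s_*\le r$ and $a-\gamma>-1$,
\[
T_2\le C\bar H\int_0^rs_*^{a-\gamma}\,ds\le Cr^{1+a-\gamma}\bar H.
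\]
This completes the proof of \eqref{goal}, and hence of $(D_{a+1-\gamma})$.

\subsection{Conclusion}
Let $a^*$ be the supremum of those $a\le2$ for which $(D_a)$ holds. By Subsection~\ref{first}, $a^*>0$. We have just shown that $a+1-\gamma(a)\le a^*$ for all $0<a<a^*$. Letting $a\to a^*$ gives $\gamma(a^*)\ge1$. By Lemma~\ref{L2} this forces $a^*=2$.

Since $\gamma_0(2)<1$, we can fix $a<2$ so close to $2$ that $\gamma_0(a)\le a/2$. Let $z\in G$ with $H(z)<\infty$. By \eqref{grad} with $t=H(z)^{1/(p+b)}$,
\begin{equation}\label{fin1}
\br{Du(z)}^{p+b}\le CH(z).
\end{equation}
Apply \eqref{sa} with $\gamma=a/2$, $\Lambda=\min\{t,\br{Du(z)}\}\approx\br{Du(z)}$ and $\varrho^a=\Lambda^p/H(z)$. We obtain
\begin{equation}\label{fin2}
|\sigma(z)|^2\br{Du(z)}^{2-p}\le C\Lambda^p\varrho^{-a}=CH(z).
\end{equation}

In cases i) and ii), choose $I$ with $S_I\subset G$ and take $\psi=\phi_I$ in \eqref{Cac1}. Then \eqref{fin2} and \eqref{H} give $\int_{B_\rho}|Dv|^2\le C$. Theorem~\ref{T1} is proved.

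For Theorem~\ref{T2} we have $G=B_{\rho_2}$. So \eqref{fin2} and Lemma~\ref{L3} with $s=p$ bound $Dv$ in $L^2(B_\rho)$. Moreover $b=a\min\{1,q-p\}\ge q-p$ if $a$ is close enough to $2$. Then \eqref{fin1} bounds $Du$ in $L^q(B_\rho)$. \qed

\section{Proof of Theorem~\ref{T3} and Corollary~\ref{Cor}}\label{S5}

Let $u_\eps\in u_0+W^{1,q}_0(\Omega;\R^N)$ be the solution for the field $A_\eps$ in \eqref{Aeps}, and let $\sigma_\eps=A_\eps(Du_\eps)$. Testing with $u_\eps-u_0$ gives
\[
\int_\Omega\sigma_\eps\cdot Du_\eps\le\|\sigma_\eps\|_{L^{\ell'}}\|Du_0\|_{L^\ell}.
\]
By \eqref{K0}, $u_\eps$ is bounded in $W^{1,p}(\Omega)$. By Theorem~\ref{T1}, $Du_\eps$ is bounded in $L^q_\loc$ and $V(Du_\eps)$ in $W^{1,2}_\loc$. Along a subsequence, $u_\eps$ converges weakly to some $u\in(u_0+W^{1,p}_0)\cap W^{1,q}_\loc$, and $Du_\eps\to Du$ almost everywhere. The fields $\sigma_\eps$ are bounded in $L^{q'}_\loc$, so they converge weakly there to $A(Du)$. Hence $u$ is a weak solution, and Theorem~\ref{T3} follows.

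Now let $u$ be as in Corollary~\ref{Cor} and let $B\Subset\Omega$ be a ball. Take mollifications $w_k\to u$ and numbers $\eps_k\to0$ with $\eps_k\int_B\Phi_q(Dw_k)\to0$. Let $u_k$ minimize $\int_B(F+\eps_k\Phi_q)(Dw)$ over $w\in w_k+W^{1,q}_0(B)$. By minimality and Jensen's inequality,
\[
\limsup_{k\to\infty}\int_BF(Du_k)\le\int_BF(Du).
\]
So $u_k$ is bounded in $W^{1,p}(B)$. By lower semicontinuity and strict convexity it converges weakly to $u$. Theorem~\ref{T1}~ii) applies to $u_k$ uniformly in $k$, which proves the first assertion.

The second assertion follows from \cite[Theorem 2.1]{Mar}. By that theorem, for $N=1$, $p\ge2$ and $(n-2)q<np$, every $W^{1,q}_\loc$ solution for a $C^1$ field satisfying \eqref{C} is locally Lipschitz. \qed

\section{Proof of Theorem~\ref{T4}}\label{S6}

The notation in this section is independent of \eqref{exp}.

\subsection{A point singularity}
Assume $q>np/(n-2)$ and put
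\[
\beta=n/q,\qquad\kappa=n-p\beta>2,\qquad\mu=n-1-(p-1)\beta>0.
\]
We construct a convex $F$ with $D^2F\approx\br\xi^{p-2}\mathrm{Id}$ and a minimizer with $|Du|\approx|x|^{-\beta}$.

For a large integer $k$ and $t\in[-1,1]$, let $s=(1+t)/2$ and $K(t)=s^k-c_k$. Here $c_k$ is chosen so that $\int_{-1}^1K(t)(1-t^2)^{\frac{n-3}2}dt=0$. Then $|K|\le1$ and $c_k\to0$. For $\omega,\omega'\in S^{n-1}$ there is a finite expansion
\[
K(\omega\cdot\omega')=\sum_{\alpha=1}^Nb_\alpha Y_\alpha(\omega)Y_\alpha(\omega')
\]
in real spherical harmonics, with $-\Delta_SY_\alpha=\lambda_\alpha Y_\alpha$ and $\lambda_\alpha>0$. Replacing $b_\alpha$ by $b_\alpha/\lambda_\alpha$ defines a polynomial $L(\omega\cdot\omega')$. It satisfies
\begin{equation}\label{ode}
\begin{gathered}
(1-t^2)L''-(n-1)tL'=-K,\\
L'(t)=(1-t^2)^{-\frac{n-1}2}\int_t^1K(\tau)(1-\tau^2)^{\frac{n-3}2}d\tau.
\end{gathered}
\end{equation}
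For $x=r\omega$ set
\[
u^\alpha=r^{1-\beta}Y_\alpha(\omega),\qquad
\sigma^\alpha=b_\alpha r^{-(p-1)\beta}\Big(Y_\alpha\,\omega+\frac\mu{\lambda_\alpha}\nabla_SY_\alpha\Big).
\]
Then $u\in W^{1,p}(B_1)$, and $\dv\sigma=0$ away from the origin. Since $\mu>0$, this also holds across the origin in the sense of distributions.

Let $t=\omega\cdot\omega'$, and let $\nabla_S'$ act on $\omega'$. For any smooth $f$,
\[
\omega\cdot\nabla_S'f(t)=\omega'\cdot\nabla_Sf(t)=(1-t^2)f'(t).
\]
Also, by \eqref{ode},
\[
\nabla_S\cdot\nabla_S'L(t)=-t(1-t^2)L''+(n-2+t^2)L'=tK+(n-2)(1-t^2)L'.
\]
Since $Du^\alpha(\omega')=(1-\beta)Y_\alpha(\omega')\omega'+\nabla_SY_\alpha(\omega')$, we find
\[
\sigma(\omega)\cdot Du(\omega')=P(t):=\kappa tK+(1-t^2)K'+\mu(n-1-\beta)(1-t^2)L'.
\]
Put $e_k(t)=\kappa c_k(1-t)+\mu(n-1-\beta)(1-t^2)L'(t)$. Using $k(1-s)s^k\le1-s^k$, we get
\[
P(1)-P(t)=\kappa(1-ts^k)-2k(1-s)s^k-e_k(t)\ge(\kappa-2)(1-s^k)-|e_k(t)|.
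\]
By \eqref{ode} and the zero mean of $K$, we have $|L'|\le C(n)$, and $L'\to0$ locally uniformly in $(-1,1)$ as $k\to\infty$. Hence $|e_k(t)|\le C(1-t)$ uniformly in $k$, and $\sup|e_k|\to0$. On the other hand, $1-s^k\ge\frac14\min\{1,k(1-t)\}$. As $\kappa>2$, we can fix $k$ so large that $P(1)-P(t)\ge c(1-t)$ with $c>0$.

Divide $\sigma$ by $P(1)=\kappa(1-c_k)>0$. Then $\xi_\omega=Du(\omega)$ and $\sigma_\omega=\sigma(\omega)$ satisfy
\begin{equation}\label{supp}
\sigma_\omega\cdot\xi_\omega=1,\qquad\sigma_\omega\cdot(\xi_\omega-\xi_{\omega'})\ge c|\omega-\omega'|^2.
\end{equation}

We now build the integrand. Let $\mathbf n_\omega=\sigma_\omega/|\sigma_\omega|$ and $\zeta_\omega=\xi_\omega-\eps\mathbf n_\omega$. These depend smoothly on $\omega$. For small $\eps>0$, \eqref{supp} gives, with a new $c>0$,
\[
\mathbf n_\omega\cdot\zeta_\omega\ge c,\qquad\mathbf n_\omega\cdot(\zeta_\omega-\zeta_{\omega'})\ge c|\zeta_\omega-\zeta_{\omega'}|^2.
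\]
So for large $R$, each ball $\overline B_R(\zeta_\omega-R\mathbf n_\omega)$ contains $0$ and all the points $\zeta_{\omega'}$. Consider the convex body
\[
\mathcal C=\overline B_\eps(0)+\bigcap_\omega\overline B_R(\zeta_\omega-R\mathbf n_\omega).
\]
It has $0$ in its interior, and $\xi_\omega\in\partial\mathcal C$ with outer normal $\mathbf n_\omega$. At every boundary point it has an inner tangent ball of radius $\eps$ and an enclosing tangent ball of radius $R+\eps$. Thus $\partial\mathcal C$ is $C^{1,1}$, with principal curvatures between $(R+\eps)^{-1}$ and $\eps^{-1}$. The Minkowski functional $g$ of $\mathcal C$ therefore satisfies $g^2\in C^{1,1}$ and $D^2(g^2)\approx\mathrm{Id}$. Moreover $g(\xi_\omega)=1$, and $Dg(\xi_\omega)=\sigma_\omega$ by \eqref{supp}.

Let $F=f\circ g$, where $f'(\tau)=\tau$ for $\tau\le1$ and $f'(\tau)=\tau^{p-1}$ for $\tau\ge1$. Since $f''(\tau)\approx f'(\tau)/\tau\approx\br\tau^{p-2}$,
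\[
D^2F=f''(g)\,Dg\otimes Dg+f'(g)D^2g\approx\br\xi^{p-2}\mathrm{Id}.
\]
So $A=DF$ satisfies \eqref{C} and has standard $p$-growth. In $B_1$ we have $g(Du)=r^{-\beta}\ge1$, and hence $A(Du)=\sigma$. Let $u_0$ be smooth and equal to $u$ near $\partial B_1$. Then $u$ is the unique distributional solution, and the unique minimizer, in $u_0+W^{1,p}_0(B_1)$. Since $|Du|^q\approx|x|^{-n}$, problem \eqref{dir} has no weak solution.

Finally, the maps $u_\eps$ of Section~\ref{S5} minimize $\int(F+\eps\Phi_q)(Dw)$ in $u_0+W^{1,q}_0$. By density and the $p$-growth of $F$, they form a minimizing sequence for $\int F(Dw)$ as $\eps\to0$. They therefore converge weakly to $u$ in $W^{1,p}(B_1)$, and $\|Du_\eps\|_{L^q(B_{1/2})}\to\infty$. This proves a).

\subsection{Concentration along a line}
We treat b)--e) together. Let $\delta\in(0,1)$ be small and $\Lambda=\delta^{-(n-1)/p}$. Write $x=(x_1,x')$ and $\xi=(\xi_1,\xi')$. In d) and e), identify the target $\R^2$ with $\mathbb C$. Define $T=\Lambda^{p-2}T_0$ by
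\[
T_0\xi=\begin{cases}(\delta^{-2}\xi_1,\xi')&\text{in b), c)},\\ \xi+\delta^{-1}(i\xi_2,i\xi_1,0,\dots,0)&\text{in d), e)}.\end{cases}
\]
In the second case $T_0-\mathrm{Id}$ is skew-symmetric. In both cases $|\xi|_0:=(T_0\xi\cdot\xi)^{1/2}\ge|\xi|$.

Fix a nonzero function $\chi\ge0$ in $C_c^\infty(\R^{n-1})$, of the variable $k=(k_2,\dots,k_n)$, with support in $\{k_2>1\}$. Put
\[
w(x)=\Lambda\delta\int e^{\mu(k)x_1+ik\cdot x'/\delta}\chi(k)\,dk.
\]
In b) and c), take $\mu=|k|$ and replace $w$ by its imaginary part. In d) and e), take
\[
\mu=-|k|^2\Big/\Big(k_2+\sqrt{k_2^2+\delta^2|k|^2}\Big),
\]
which solves $\delta^2\mu^2-2k_2\mu-|k|^2=0$. In all cases $\dv(TDw)=0$. The function $\mu$ is smooth on $\operatorname{supp}\chi$, uniformly in $\delta$. Hence $\delta^{-1}|\partial_1w|+|Dw|\le C\Lambda\br{x'/\delta}^{-n}$ in $B_1$. It follows that
\begin{equation}\label{w}
\int_{B_1}\br{Dw}^p+\Lambda\delta\int_{B_1}|TDw|\le C,\qquad\Lambda_1:=\Lambda+\sup_{B_1}|Dw|_0\le C\Lambda.
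\end{equation}
Evaluating $\partial_2w$ near $x'=0$, we also find $c_0>0$ such that $|Dw|\ge c_0\Lambda$ on the tube
\[
Z=B_{1/2}\cap\{|x'|<c_0\delta\},\qquad|Z|\approx\Lambda^{-p}.
\]

Let $\eps\in(0,1)$ and $t=\eps\Lambda\delta$. We construct a continuous monotone field $\mathcal B$ with $\mathcal B(0)=0$ and $|\mathcal B(\xi)|\le C_\eps\br\xi^{q-1}$ such that, for all $\xi$ and at every point of $B_1$,
\begin{equation}\label{star}
(\mathcal B(\xi)-TDw)\cdot(\xi-Dw)\ge\Lambda^{p-2}\min\{(|\xi-Dw|-t)_+,\Lambda\}^2-t|TDw|.
\end{equation}
It will be a gradient in b) and c), and it will satisfy the two upper bounds of \eqref{C} in c) and e). All constants are independent of $\delta$.

\smallskip
\emph{Cases {\rm b), c)} with $q\ge2$, and case {\rm d)}.} The hypotheses say that $\delta^{-q}\le\Lambda^{q-p}$ in b) and c), and that $\delta^{1-q}\le\Lambda^{q-p}$ in d). Each gives $\|T\|\le C_\eps t^{q-2}$. Let $\mathcal B$ be the inverse of the maximal, strongly monotone map $X\mapsto T^{-1}X+t\,\partial|X|$. It is Lipschitz and monotone, it vanishes for $|\xi|\le t$, and
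\[
\mathcal B(\xi)=T(\xi-te)\qquad\text{with }|e|\le1,\quad e\cdot\mathcal B(\xi)\ge0.
\]
The growth bound follows. Writing $\xi-Dw=(\xi-te-Dw)+te$ gives \eqref{star}. If $T$ is symmetric, $\mathcal B$ is the gradient of the convex conjugate of $\frac12T^{-1}X\cdot X+t|X|$, and its Lipschitz constant is at most $\|T\|$. Then $|D\mathcal B(\xi)|\le C_\eps\br\xi^{q-2}$.

\smallskip
\emph{Cases {\rm b), c)} with $q<2$.} Let $\mathcal B(\xi)=\min\{1,\Lambda_1/|\xi|_0\}\,T\xi$. This is the gradient of a convex increasing function of $|\xi|_0$. It equals $T\xi$ when $|\xi-Dw|_0\le\Lambda$, so \eqref{star} follows from monotonicity along the segment from $Dw$ to $\xi$. Since $\delta^{-q}\le\Lambda^{q-p}$,
\[
|\mathcal B(\xi)|\le\Lambda^{p-2}\big(\delta^{-2}\min\{|\xi_1|,\Lambda_1\delta\}+\min\{|\xi'|,\Lambda_1\}\big)\le C\br\xi^{q-1}.
\]
In c) we even have $\delta^{-2}\le\Lambda^{q-p}$. Hence $|D\mathcal B(\xi)|\le C\Lambda^{q-2}\min\{1,\Lambda_1/|\xi|\}\le C\br\xi^{q-2}$.

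\smallskip
\emph{Case {\rm e)}.} Here $s:=np/(n-1)\le\min\{2,(p+q)/2\}$ and $\|T\|\le2\Lambda^{s-2}$. Let $\psi$ be a smooth cut-off between $\{|\xi|\le2\}$ and $\{|\xi|\le3\}$. Let $\Psi$ be smooth, convex and radial, zero for $|\xi|\le1$, with $D^2\Psi>0$ for $2\le|\xi|\le3$ and $|D^2\Psi|\le C\br\xi^{-1}$. For a large constant $C_1$, the field
\[
\mathcal B(\xi)=\psi(\xi/\Lambda_1)\,T\xi+C_1\Lambda^{s-1}(D\Psi)(\xi/\Lambda_1)
\]
is monotone. It equals $T\xi$ for $|\xi|\le\Lambda_1$, so \eqref{star} holds as before. Moreover
\[
|D\mathcal B(\xi)|\le C\Lambda^{s-2}\min\{1,\Lambda_1/|\xi|\}\le C\br\xi^{s-2},
\]
which gives all the required upper bounds.

\smallskip
To conclude, choose $\eps'\in(0,1)$ with $\eps'\int_{B_1}\Phi_q(Dw)\le\eps$, and set
\[
A=\mathcal B+\eps D\Phi_p+\eps'D\Phi_q.
\]
This field belongs to the required class, with $m,M$ depending on $\eps$ but not on $\delta$. Let $u\in w+W^{1,q}_0(B_1)$ solve $\dv A(Du)=0$. Test this system and $\dv(TDw)=0$ with $u-w$. By \eqref{star}, \eqref{w} and the convexity of $\Phi_p$ and $\Phi_q$,
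\[
\Lambda^{p-2}\int_{B_1}\min\{(|Du-Dw|-t)_+,\Lambda\}^2+\eps\int_{B_1}\Phi_p(Du)\le C\eps,
\]
with $C$ independent of $\eps$ and $\delta$. In particular $\|Du\|_{L^p(B_1)}\le C$. Recall that $t\le\eps\Lambda$ and $|Z|\approx\Lambda^{-p}$. For a sufficiently small fixed $\eps$, the first term therefore forces $|Du|\ge c_0\Lambda/2$ on at least half of $Z$. Hence
\[
\int_{B_{1/2}}|Du|^q\ge c\Lambda^{q-p}\to\infty\qquad\text{as }\delta\to0.
\]
This proves b)--e). \qed

\begin{thebibliography}{99}

\bibitem{BGS} L.~Beck, F.~Gmeineder, M.~Sch\"affner, \emph{Non-uniformly elliptic variational problems on BV}, arXiv:2601.23195.

\bibitem{BS1} P.~Bella, M.~Sch\"affner, \emph{On the regularity of minimizers for scalar integral functionals with $(p,q)$-growth}, Anal. PDE 13 (2020).

\bibitem{BS2} P.~Bella, M.~Sch\"affner, \emph{Lipschitz bounds for integral functionals with $(p,q)$-growth conditions}, Adv. Calc. Var. 17 (2024).

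\bibitem{BCSV} M.~Bul\'{\i}\v{c}ek, G.~Cupini, B.~Stroffolini, A.~Verde, \emph{Existence and regularity results for weak solutions to $(p,q)$-elliptic systems in divergence form}, arXiv:1611.03549.

\bibitem{CKP1} M.~Carozza, J.~Kristensen, A.~Passarelli di Napoli, \emph{Higher differentiability of minimizers of convex variational integrals}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 28 (2011), 395--411.

\bibitem{CKP2} M.~Carozza, J.~Kristensen, A.~Passarelli di Napoli, \emph{Regularity of minimizers of autonomous convex variational integrals}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 13 (2014), 1065--1089.

\bibitem{DKK} C.~De Filippis, L.~Koch, J.~Kristensen, \emph{Quantified Legendreness and the regularity of minima}, arXiv:2312.14659.

\bibitem{ELM} L.~Esposito, F.~Leonetti, G.~Mingione, \emph{Higher integrability for minimizers of integral functionals with $(p,q)$ growth}, J. Differential Equations 157 (1999), 414--438.

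\bibitem{Gia} M.~Giaquinta, \emph{Growth conditions and regularity, a counterexample}, Manuscripta Math. 59 (1987), 245--248.

\bibitem{Giu} E.~Giusti, \emph{Direct Methods in the Calculus of Variations}, World Scientific, 2003.

\bibitem{Haj} P.~Haj\l asz, \emph{Sobolev spaces on an arbitrary metric space}, Potential Anal. 5 (1996), 403--415.

\bibitem{HS} J.~Hirsch, M.~Sch\"affner, \emph{Growth conditions and regularity, an optimal local boundedness result}, Commun. Contemp. Math. 23 (2021).

\bibitem{Mar} P.~Marcellini, \emph{Regularity and existence of solutions of elliptic equations with $p,q$-growth conditions}, J. Differential Equations 90 (1991), 1--30.

\bibitem{Sch} M.~Sch\"affner, \emph{Higher integrability for variational integrals with non-standard growth}, Calc. Var. Partial Differential Equations 60 (2021), Paper No.~77.

\bibitem{Sch2} M.~Sch\"affner, \emph{Lipschitz bounds for nonuniformly elliptic integral functionals in the plane}, Proc. Amer. Math. Soc. 152 (2024).

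\bibitem{SY} V.~\v{S}ver\'ak, X.~Yan, \emph{Non-Lipschitz minimizers of smooth uniformly convex functionals}, Proc. Natl. Acad. Sci. USA 99 (2002), 15269--15276.

\end{thebibliography}

\end{document}
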